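\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mean}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}

\title{Optimal moment conditions for the Local Central Limit Theorem\\ in a degenerate Random Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a symmetric diffusion on $\R^d$ whose coefficients and speed measure are measurable, stationary and ergodic. We determine all the moment exponents, borderline cases included, that guarantee the uniform quenched local central limit theorem. Under first moments alone we prove the quenched invariance principle and the local central limit theorem in total variation. The proof of the invariance principle also covers the random conductance model on $\Z^d$.
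\end{abstract}

\section{Description of the Main Results}

Let $d\geq2$, and let $\{\tau_x\}_{x\in\R^d}$ be a jointly measurable, measure-preserving and ergodic group of transformations of a probability space $(\Omega,\mathcal G,\mu)$. For a random variable $f$ write $f^\omega(x):=f(\tau_x\omega)$. The environment consists of a random symmetric matrix $a$ and of random variables $\lambda,\Lambda,\theta$ with values in $(0,\infty)$ such that
\begin{itemize}
\item[$(a.1)$] $\lambda|\xi|^2\leq \xi\cdot a\xi\leq\Lambda|\xi|^2$ for all $\xi\in\R^d$, almost surely;
\item[$(a.2)$] $\Lambda\in L^p(\mu)$, $\lambda^{-1}\in L^q(\mu)$ and $\theta\in L^r(\mu)$, for given $p,q,r\in[1,\infty]$.
\end{itemize}
We study the diffusion $(X,\PR^\omega_x)$ with formal generator
\[
L^\omega u=\frac1{\theta^\omega}\nabla\cdot(a^\omega\nabla u).
\]
It is defined, for almost every starting point, by the closure of the form $\int a^\omega\nabla u\cdot\nabla v\,dx$ on $C_0^\infty(\R^d)$ in $L^2(m^\omega)$, where $m^\omega:=\theta^\omega dx$.

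Chiarini and Deuschel \cite{CD15} proved a quenched local central limit theorem, uniform on compact sets, for $\theta=\Lambda$ and $1/p+1/q<2/d$. They take the quenched central limit theorem as an additional hypothesis, which they verified in \cite{CD16} for locally bounded $\Lambda^\omega$ and $1/\lambda^\omega$. For random conductances on $\Z^d$, the local limit theorem for the constant speed walk holds in the same range and can fail if $1/p+1/q>2/d$ \cite{ADS16}; general speed measures are treated in \cite{AT}. For the variable speed walk, which corresponds to $\theta\equiv1$, Bella and Sch\"affner \cite{BSpar} reached $1/p+1/q<2/(d-1)$ with $p>1$ and $q>d/2$.

The quenched invariance principle on $\Z^d$ is known for $p=q=1$ if $d=2$ \cite{Biskup}, and for $1/p+1/q<2/(d-1)$ if $d\geq3$ \cite{BSqip}, which improves on \cite{ADS15}. It can fail when only moments of order less than one are finite \cite{BBT}. First moments have been conjectured to suffice in every dimension, see \cite[Section 3.1]{Andres}. For diffusions in a periodic potential this is a theorem of Ba and Mathieu \cite{BM}.

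Our first result needs first moments only. Put $\bar\theta:=\mean_\mu[\theta]$ and, for a positive definite matrix $\Sigma$,
\[
g_t(x):=\frac{1}{\bar\theta\sqrt{(2\pi t)^d\det\Sigma}}\exp\Bigl(-\frac{x\cdot\Sigma^{-1}x}{2t}\Bigr).
\]

\begin{theorem}\label{thm:first}
Assume $(a.1)$ and $(a.2)$ with $p=q=r=1$. There is a deterministic positive definite matrix $\Sigma$ such that the following holds for $\mu$-almost all $\omega$ and almost all $o\in\R^d$.
\begin{itemize}
\item[(i)] Under $\PR_o^\omega$ the process does not explode, and $(\eps X_{t/\eps^2})_{t\geq0}$ converges in law in $C([0,\infty),\R^d)$, as $\eps\to0$, to a Brownian motion with covariance $\Sigma$.
\item[(ii)] For every $t>0$ the law of $X_t$ has a density $p_t^\omega(o,\cdot)$ with respect to $m^\omega$, and
\begin{equation}\label{eq:L1}
\lim_{t\to\infty}\int_{\R^d}|p_t^\omega(o,x)-g_t(x-o)|\,m^\omega(dx)=0.
\end{equation}
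\end{itemize}
\end{theorem}

The second result says exactly when the convergence is uniform. We call $(p,q,r)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\begin{aligned}
&\frac1p+\frac1q<\frac2{d-1}\quad\text{and}\quad\frac1q+\frac1r<\frac2d &&\text{in the case }d\geq3,\\
&\frac1q+\frac1r\leq1\quad\text{and}\quad r>1&&\text{in the case }d=2.
\end{aligned}
\end{equation}
All suprema in the space variable are essential suprema.

\begin{theorem}\label{thm:main}
Let $p,q,r\in[1,\infty]$.
\begin{itemize}
\item[(i)] Let $(p,q,r)$ be admissible and assume $(a.1)$ and $(a.2)$. Then for $\mu$-almost all $\omega$ and almost all $o$
\begin{equation}\label{eq:Linfty}
\lim_{t\to\infty}t^{d/2}\sup_{x\in\R^d}|p_t^\omega(o,x)-g_t(x-o)|=0.
\end{equation}
If $\Lambda^\omega$, $1/\lambda^\omega$, $\theta^\omega$, $1/\theta^\omega$ are almost surely locally bounded, this holds for all $o$.
\item[(ii)] If $(p,q,r)$ is not admissible, there is an environment satisfying $(a.1)$ and $(a.2)$, in which these four fields are locally bounded, such that for $\mu$-almost all $\omega$, all $o$ and all $R>0$
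\[
\limsup_{t\to\infty}t^{d/2}\sup_{|x-o|\leq R\sqrt t}|p_t^\omega(o,x)-g_t(x-o)|>0.
\]
One can take $\theta=\Lambda$ if $r=p$, and $\theta\equiv1$ if $r=\infty$.
\end{itemize}
\end{theorem}

\paragraph{The method.} Under first moments the corrector need not be sublinear everywhere, as shown on the lattice in \cite{BCKW}, where it is suggested to control it only at the points visited by the process. We compare its values at two points where the maximal function of an error term is small. Such points form a \emph{stationary} set, so Kac's formula applies to the excursions away from it. Together with a forward--backward martingale decomposition, in the spirit of \cite{DFGW,LZ}, it shows that the diameter of an excursion is square integrable. This gives the invariance principle without any heat kernel estimate. Observing the process on a good set is an idea from the i.i.d.\ theory \cite{BP,Mathieu}, and maximal functions of the coefficients are used in \cite{BM}.

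On a similar stationary set the heat kernel cannot concentrate, and this leads to \eqref{eq:L1}. To pass to \eqref{eq:Linfty} we do not use a parabolic Harnack inequality. The sup-convolution in time of a bounded caloric function satisfies an \emph{elliptic} inequality $-Lv\leq K$. The two conditions in \eqref{eq:adm} then enter separately: the one on $(q,r)$ bounds mean exit times, and the one on $(p,q)$ gives the elliptic maximal inequality of Bella and Sch\"affner \cite{BSell}. The counterexamples are built from traps when the first condition fails and from insulated wires when the second fails.

\begin{remark}
For $\theta=\Lambda$, Theorem \ref{thm:main} removes the central limit hypothesis from \cite[Theorem 1.1]{CD15} and makes the convergence uniform on $\R^d$. It also decides the line $1/p+1/q=2/d$: the statement holds there if $d=2$ and $p>1$, and fails otherwise. For $\theta\equiv1$, the condition $1/(p-1)+1/q<2/d$ indicated in \cite{CD15} is replaced by the exact one. This is $1/p+1/q<2/(d-1)$ and $q>d/2$ if $d\geq3$, while $p=q=1$ suffices if $d=2$.
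\end{remark}

\begin{remark}
The proof of Theorem \ref{thm:first}(i) also gives the first moment conjecture on $\Z^d$; see Theorem \ref{thm:lattice}.
\end{remark}

Sections \ref{sec:det} and \ref{sec:cal} are deterministic and contain the elliptic and the parabolic estimates. Section \ref{sec:qip} proves the invariance principle and Section \ref{sec:lclt} the local limit theorems. The counterexamples are in Section \ref{sec:opt}. Standard facts on Dirichlet forms and maximal functions are collected in the appendices.

\section{Deterministic Model and Elliptic inequalities}\label{sec:det}

\subsection{Media and subsolutions}

A \emph{medium} consists of a measurable symmetric matrix field $a$ and positive functions $\lambda,\Lambda,\theta$ on $\R^d$ such that
\begin{itemize}
\item[$(b.1)$] $\lambda|\xi|^2\leq\xi\cdot a\xi\leq\Lambda|\xi|^2$ almost everywhere, and $\Lambda,\lambda^{-1},\theta\in L^1_{loc}(\R^d)$.
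\end{itemize}
Let $m:=\theta dx$ and $\E(u,v):=\int a\nabla u\cdot\nabla v\,dx$. We write $\F$ for the closure of $C_0^\infty(\R^d)$, and $\F_U$ for that of $C_0^\infty(U)$, with respect to $\E_1$, where $\E_\alpha:=\E+\alpha(\cdot,\cdot)_{L^2(m)}$. The semigroup and the resolvent are $P_t$ and $G_\alpha$, and those of $(\E,\F_U)$ are $P_t^U$ and $G_\alpha^U$. We put $B_R:=B(0,R)$, $(f)_B:=|B|^{-1}\int_Bf\,dx$ and $\M f(x):=\sup_{\rho>0}(|f|)_{B(x,\rho)}$.

For $v$ locally in $\F$, we say that $-Lv\leq K$ in an open set $U$ if $\E(v,\phi)\leq K\int\phi\,dm$ for all $0\leq\phi\in C_0^\infty(U)$. The inequality then extends to all $0\leq \phi\in\F$ with compact support in $U$. For bounded $v$ and $\zeta\in C_0^\infty(\R^d)$, Young's inequality gives
\begin{equation}\label{eq:cacc}
\E(v,\zeta^2v)\geq\frac12\int\zeta^2a\nabla v\cdot\nabla v\,dx-2\int\Lambda v^2|\nabla\zeta|^2dx.
\end{equation}

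The estimates in $L^\infty$ will be uniform over families of media with the following property.
\begin{itemize}
\item[$(b.2)$] The triple $(p,q,r)$ is admissible. For every ball $B$, the functions $\Lambda,\lambda^{-1},\theta$ of the family are bounded in $L^p(B),L^q(B),L^r(B)$ respectively. The functions $\Lambda$, and $\lambda^{-q}$ if $q<\infty$, are uniformly integrable on $B$. Finally, $|B\cap\{\theta<\eps\}|\to0$ uniformly as $\eps\to0$.
\end{itemize}
Convergence in measure always refers to Lebesgue measure on bounded sets. By the last part of $(b.2)$, if $\int|f_n|\,dm_n$ tends to zero (or is bounded) along a sequence of such media, then $f_n$ tends to zero (or is bounded) in measure.

\subsection{Mean exit times}

The next proof is a dyadic form of the level set argument of Talenti \cite{Talenti}.

\begin{proposition}\label{prop:exit}
Let $q,r$ be as in \eqref{eq:adm}, and let $B$ be a ball with $\lambda^{-1}\in L^q(B)$ and $\theta\in L^r(B)$. There is $w_B\in\F_B$ with $\E(w_B,\phi)=\int\phi\,dm$ for all $\phi\in\F_B$, and
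\[
0\leq w_B\leq C(d,q,r)\,|B|^{\frac2d-\frac1q-\frac1r}\,\|\lambda^{-1}\|_{L^q(B)}\|\theta\|_{L^r(B)}.
\]
\end{proposition}
\begin{proof}
It suffices to prove the bound for $w=G^B_\alpha1$. Indeed, $\E(w,w)\leq\int w\,dm$, so we can then take a weak limit in $\F_B$ as $\alpha\downarrow0$.

Let $v_j:=2^{-j}|B|$ and $t_j:=\inf\{t\geq0:|\{w>t\}|\leq v_j\}$, so that $t_0=0$ and $t_j\uparrow\sup w$. Put $h_j:=t_{j+1}-t_j$, $E_j:=\{t_j<w<t_{j+1}\}$ and $\phi_j:=(w-t_j)_+\wedge h_j$. The function $\phi_j$ equals $h_j$ on a set of measure at least $v_{j+1}$. By the Sobolev inequality in $W_0^{1,1}(B)$,
\[
h_j^2v_j^{2-2/d}\leq C\|\nabla\phi_j\|_{L^1}^2\leq C\,\E(w,\phi_j)\int_{E_j}\lambda^{-1}dx\leq Ch_j\int_{\{w>t_j\}}\theta\,dx\int_{E_j}\lambda^{-1}dx.
\]
Let $\theta^*$ be the decreasing rearrangement of $\theta1_B$ and $\theta^{**}(v):=v^{-1}\int_0^v\theta^*$. Since $|E_j|\leq|\{w>t_j\}|\leq v_j$,
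\[
h_j\leq Cv_j^{\frac2d-\frac1q-\frac1r}\cdot\|\lambda^{-1}\|_{L^q(E_j)}\cdot v_j^{1/r}\theta^{**}(v_j).
\]
The last factor is at most $\|\theta\|_{L^r(B)}$, so for $1/q+1/r<2/d$ we sum a geometric series. Otherwise $d=2$, $1/q+1/r=1$ and $r>1$. The sets $E_j$ are disjoint, so the middle factor has $\ell^q$ norm at most $\|\lambda^{-1}\|_{L^q(B)}$. By Hardy's inequality the last factor has $\ell^r$ norm at most $2\|\theta^{**}\|_{L^r}\leq C\|\theta\|_{L^r(B)}$. H\"older's inequality then bounds $\sum_jh_j$.
\end{proof}

\subsection{From convergence in measure to uniform bounds}

We use the following estimates of Bella and Sch\"affner. Let $v$ be bounded with $-Lv\leq0$ in a neighborhood of a closed ball $B$. If $d\geq3$ and $1/p+1/q<2/(d-1)$, then by \cite[Theorem 2]{BSell}
\begin{equation}\label{eq:BS3}
\sup_{\frac14B}v\leq C\,(v_+)_B,
\end{equation}
where $C$ depends only on $d,p,q$ and on an upper bound for $|B|^{-1/p-1/q}\|\Lambda\|_{L^p(B)}\|\lambda^{-1}\|_{L^q(B)}$. If $d=2$, then with an absolute constant $C$
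\begin{equation}\label{eq:BS2}
\sup_{\frac14B}v\leq C\,(v_+)_B+C\,(\lambda^{-1})_B^{1/2}\,(\Lambda v_+^2)_B^{1/2}.
\end{equation}
Indeed, the proof of \cite[Proposition 1]{BSell}, applied on $B'=\frac12B$, bounds the left side by a constant times $(v_+)_{B'}+|B'|^{1/2}(\lambda^{-1})_{B'}^{1/2}(a\nabla v_+\cdot\nabla v_+)_{B'}^{1/2}$, and \eqref{eq:cacc} for $v_+$ bounds the energy. The solution space in \cite{BSell} is the completion of smooth functions for the norm $(\int_B a\nabla u\cdot\nabla u+|a|u^2\,dx)^{1/2}$. It contains the bounded elements of $\F$, since these are limits, in energy and almost everywhere, of uniformly bounded smooth functions.

\begin{proposition}\label{prop:ell}
Consider a sequence of media satisfying $(b.2)$, an open set $U$ and a continuous function $h$. Let $v_n$ be uniformly bounded, with $-L_nv_n\leq K$ in $U$ for some $K\geq0$, and $v_n\to h$ in measure on $U$. Then $\limsup_n\sup_{U'}(v_n-h)\leq0$ for every compact $U'\subset U$.
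\end{proposition}
\begin{proof}
Fix $\delta>0$. Cover $U'$ by finitely many balls $\frac14B$, so small that $2B\subset U$, that $h$ oscillates by at most $\delta$ on $B$, and that $Kw^n_{2B}\leq\delta$ for every $n$. This is possible by Proposition \ref{prop:exit}. In the borderline case we have $q<\infty$ and use the uniform integrability of $\lambda_n^{-q}$.

The function $\tilde v_n:=v_n-Kw^n_{2B}-\sup_Bh$ satisfies $-L_n\tilde v_n\leq0$ in $2B$. Its positive part is uniformly bounded and tends to zero in measure on $B$. Hence the right side of \eqref{eq:BS3} tends to zero, and so does that of \eqref{eq:BS2}, by the uniform integrability of $\Lambda_n$. We get $\limsup_n\sup_{\frac14B}(v_n-h)\leq2\delta$.
\end{proof}

\section{Estimates for the heat semigroup}\label{sec:cal}

\subsection{A non-concentration inequality}

In this subsection only $(b.1)$ is assumed. For $K\geq1$ define
\[
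\Gamma_K:=\Bigl\{\theta\leq K,\ \M(\lambda^{-1})\leq K,\ \M(1_{\{\theta<1/K\}})\leq\tfrac14\Bigr\},\qquad h_{K,t}:=\frac1t\int_0^tP_s1_{\Gamma_K^c}\,ds.
\]

\begin{proposition}\label{prop:nonconc}
Let $f\geq0$ be bounded with $\int f\,dm=1$. For all $t,\ell>0$,
\[
\int(P_tf-\ell)_+\,dm\leq C(d,K)\,t^{-1}\ell^{-2/d}+\int f\,h_{K,t}\,dm.
\]
\end{proposition}
\begin{proof}
Let $u_s:=P_sf$ and $v_s:=u_s\wedge\ell$. We start from the usual truncation estimate for $L^1$ data, compare \cite{BG}. With $\Phi(z):=\int_0^z(y\wedge\ell)\,dy\leq\ell z$ we have $\frac d{ds}\int\Phi(u_s)\,dm=-\E(v_s,v_s)$. Hence
\begin{equation}\label{eq:trunc}
\int_0^\infty\E(v_s,v_s)\,ds\leq\ell.
\end{equation}
Choose $\rho$ with $|B_\rho|=4K/\ell$. For $x\in\Gamma_K$, splitting according to whether $\theta<1/K$ gives $(v_s)_{B(x,\rho)}\leq\ell/4+K/|B_\rho|=\ell/2$. By \eqref{eq:tele} and the Cauchy--Schwarz inequality, at almost every $x\in\Gamma_K$ with $u_s(x)>\ell$,
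\[
\ell^2\leq C\rho^2\bigl(\M|\nabla v_s|(x)\bigr)^2\leq C\rho^2K\,\M(\lambda|\nabla v_s|^2)(x).
\]
The weak type $(1,1)$ inequality for $\M$, the bound $\theta\leq K$ on $\Gamma_K$ and \eqref{eq:trunc} yield
\[
\int_0^\infty m(\Gamma_K\cap\{u_s>\ell\})\,ds\leq CK^2\rho^2\ell^{-1}=C(d,K)\,\ell^{-1-2/d}.
\]
Integrating over the levels above $\ell$ we get $\int_0^\infty\int_{\Gamma_K}(u_s-\ell)_+\,dm\,ds\leq C(d,K)\ell^{-2/d}$. By symmetry of $P_s$, the complement contributes at most $\int_0^t\int_{\Gamma_K^c}u_s\,dm\,ds=t\int fh_{K,t}\,dm$ up to time $t$. The claim follows because $\int(u_s-\ell)_+\,dm$ is non-increasing in $s$.
\end{proof}

\subsection{Uniform convergence of bounded caloric functions}

We reduce the parabolic problem to Proposition \ref{prop:ell} by a sup-convolution in time, a device borrowed from the theory of viscosity solutions.

\begin{proposition}\label{prop:par}
Consider a sequence of media satisfying $(b.2)$. Let $u_n(t)=P^n_tf_n$, where $0\leq f_n\leq M$ and $\|f_n\|_{L^2(m_n)}\leq M$. Let $h$ be continuous on $(0,\infty)\times\R^d$, and assume that $u_n(t)\to h(t)$ in measure for every $t>0$. Then $u_n(t)\to h(t)$ in $L^\infty_{loc}(\R^d)$ for every $t>0$.
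\end{proposition}
\begin{proof}
Fix $t_0>0$ and let $I:=[t_0/2,2t_0]$. By the spectral theorem $u_n\in C^1(I,\F^n)$, and $H_n:=\int_I|\partial_tu_n|^2dt$ is bounded in $L^1(m_n)$, hence in measure. For a version of $u_n$ we have $|u_n(t)-u_n(s)|^2\leq|t-s|H_n$ on $I$. Comparing with a fine finite subset of $I$, we obtain
\begin{equation}\label{eq:supt}
\sup_{t\in I}|u_n(t)-h(t)|\to0\quad\text{in measure}.
\end{equation}
Fix a sign and $K>4M/t_0$, and set
\[
v_n(x):=\sup_{t\in I}\bigl(\pm u_n(t,x)-K|t-t_0|\bigr).
\]
Then $\pm u_n(t_0)\leq v_n\leq M$, and only times with $|t-t_0|\leq t_0/4$ contribute to the supremum.

We check that $v_n\in\F^n$. The maximum over finitely many times $s_j$, one of which is $t_0$, belongs to $\F^n$. Its modulus is at most $\max_j|u_n(s_j)|$, and at almost every point its gradient is one of the $\pm\nabla u_n(s_j)$. Summing increments, its norm in $\F^n$ is at most $2\|u_n(t_0)\|_{\F^n}+2\int_I\|\partial_tu_n\|_{\F^n}dt$. Weak compactness gives $v_n\in\F^n$.

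For $0<s<t_0/4$ and $|t-t_0|\leq t_0/4$ we have
\[
\pm u_n(t)=P^n_s(\pm u_n(t-s))\leq P_s^nv_n+K|t-s-t_0|\leq P_s^nv_n+Ks+K|t-t_0|.
\]
Thus $v_n-P_s^nv_n\leq Ks$. Dividing by $s$ and letting $s\to0$ gives $-L_nv_n\leq K$ in $\R^d$. By \eqref{eq:supt}, $v_n$ converges in measure to the continuous function $h_K:=\sup_{t\in I}(\pm h(t)-K|t-t_0|)$. Proposition \ref{prop:ell} gives $\limsup_n\sup_B(\pm u_n(t_0)-h_K)\leq0$ for every ball $B$. Finally, $h_K\to\pm h(t_0)$ uniformly on $B$ as $K\to\infty$.
\end{proof}

\subsection{An anchored upper bound}

\begin{lemma}\label{lem:barrier}
Consider a family of media satisfying $(b.2)$ and let $\delta>0$. There is $\alpha\geq1$ such that every medium of the family admits $\psi\in\F$ with $0\leq\psi\leq1$, $\psi=1$ on $B_2$, $\psi\leq\delta$ outside $B_4$, and $\E_\alpha(\psi,\phi)=0$ for all $\phi\in\F$ vanishing on $B_2$.
\end{lemma}
\begin{proof}
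Let $\psi$ minimize $\E_\alpha$ among the elements of $\F$ that equal $1$ on $B_2$. Only the bound outside $B_4$ needs a proof. Take $\zeta\in C_0^\infty(B_6\setminus\bar B_2)$ equal to $1$ on $U:=B_5\setminus\bar B_3$. Testing with $\zeta^2\psi$ and using \eqref{eq:cacc} gives $\alpha\int_U\psi^2dm\leq C$. Moreover $-L\psi\leq0$ in $U$. So Proposition \ref{prop:ell} applies with $h=0$ to any sequence of media and any $\alpha_n\to\infty$. Hence for large $\alpha$ we have $\psi\leq\delta$ on $\{7/2\leq|x|\leq9/2\}$ in all the media. Then $\phi:=(\psi-\delta)_+1_{B_4^c}$ belongs to $\F$, and $0=\E_\alpha(\psi,\phi)\geq\alpha\delta\int\phi\,dm$ gives $\phi=0$.
\end{proof}

The \emph{dilations about $o$} of a medium are the media $(a,\lambda,\Lambda,\theta)(o+\rho\,\cdot)$, $\rho>0$. If $u(t)=P_tf$, then $\rho^du(\rho^2t,o+\rho x)$ evolves by the semigroup of the dilated medium and has the same mass. Let
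\[
f_\eps:=1_{B(o,\eps)}/m(B(o,\eps)).
\]

\begin{proposition}\label{prop:upper}
Assume that the family of all dilations about $o$ satisfies $(b.2)$. Then there is $C$ such that for all $\eps,t>0$ and almost all $x$
\[
P_tf_\eps(x)\leq C\bigl(\sqrt t\vee|x-o|\bigr)^{-d}.
\]
\end{proposition}
\begin{proof}
Let $o=0$. Take $\alpha$ from Lemma \ref{lem:barrier} with $3\delta=8^{-d}$, and put $\kappa:=1/(16\alpha)$. For $u(t)=P_tf$ define
\[
S(\rho):=\sup\{u(t,x):\ t\geq\kappa\rho^2\text{ or }|x|\geq\rho\}.
\]
We claim that there is $C$ such that, for every medium of the family and every bounded $f\geq0$ that vanishes outside $B_1$ and has $\int f\,dm=1$,
\begin{equation}\label{eq:rec}
S(4)\leq8^{-d}S(1)+C.
\end{equation}
Write $S=S(1)$. The function $\phi_t:=(u(t)-Se^{\alpha t}\psi)_+1_{B_1^c}$ vanishes on $B_2$, belongs to $\F$ for $t>0$, and $\phi_0=0$. Using $\E_\alpha(\psi,\phi_t)=0$ we find
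\[
\frac12\frac d{dt}\int\phi_t^2\,dm=-\E(u(t)-Se^{\alpha t}\psi,\phi_t)=-\E(\phi_t,\phi_t)\leq0.
\]
So $\phi_t=0$, and $u(t,x)\leq8^{-d}S$ for $t\leq16\kappa$ and $|x|\geq4$.

Since $\sup_xu(t,x)$ is non-increasing in $t$, it remains to bound $u(16\kappa)$ on $B_4$. If no constant works, there are media and data with $\sup_{B_4}u_n(16\kappa)>8^{-d}S_n+n$. In particular $S_n\to\infty$. For $t\geq\kappa$ the functions $u_n(t)/S_n$ are bounded by $1$ and have mass at most $1/S_n$. Proposition \ref{prop:par}, started at time $\kappa$ with $h=0$, gives $\sup_{B_4}u_n(16\kappa)/S_n\to0$. This contradiction proves \eqref{eq:rec}.

Now let $f=f_\eps$. By dilation, $S(4\rho)\leq8^{-d}S(\rho)+C\rho^{-d}$ for $\rho\geq\eps$. The last part of $(b.2)$ gives $m(B_\eps)\geq c\eps^d$, so $S(\rho)\leq C\eps^{-d}$ for all $\rho$. Iterating along $\rho=4^j\eps$ we obtain $S(\rho)\leq C\rho^{-d}$ for all $\rho>0$, with $C$ independent of $\eps$.
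\end{proof}

\section{Invariance Principle}\label{sec:qip}

In this section we assume $(a.1)$ and $(a.2)$ with $p=q=r=1$. Almost every realization satisfies $(b.1)$. The resolvents are measurable in $\omega$, being limits of Galerkin approximations from a fixed countable subset of $C_0^\infty(\R^d)$, and they are covariant under translations. The same then holds for the path measures $\PR^\omega_m:=\int\PR_x^\omega\,m^\omega(dx)$.

\subsection{The environment seen from the particle}

We first check that the process does not explode. The function $h_k:=1-G_11_{B_k}$ takes values in $[0,1]$ and satisfies $\E_1(h_k,\phi)=0$ for $\phi\in\F$ with compact support in $B_k$. Using \eqref{eq:cacc} and letting $k\to\infty$, we find for $h:=1-G_11$
\[
\mean_\mu\int_{B_R}h^2\,dm^\omega\leq CR^{d-2}\,\mean_\mu[\Lambda].
\]
By stationarity the left side is proportional to $R^d$. Hence $h=0$.

Let $\nu:=\theta\mu/\bar\theta$. By translation invariance there is a probability measure $\bP$ on $\Omega\times C([0,\infty),\R^d)$ such that for measurable $F\geq0$
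\begin{equation}\label{eq:palm}
\mean_\mu\int\mean_x^\omega\bigl[F(x,\tau_x\omega,X-x)\bigr]\,m^\omega(dx)=\bar\theta\int\bE[F(x,\omega,X)]\,dx.
\end{equation}
Disintegrate it as $\bP=\nu(d\omega)\bP^\omega(dX)$. For almost all $(\omega,x)$, the law of $X-x$ under $\PR_x^\omega$ is $\bP^{\tau_x\omega}$. It is therefore enough to prove the invariance principle under $\bP^\omega$ for almost every $\omega$.

Put $\eta_t:=\tau_{X_t}\omega$. By the Markov property, given $\omega$ and the path up to time $t$, the law of $X_{t+\cdot}-X_t$ is $\bP^{\eta_t}$. For a random vector $V$ let $\|V\|_a^2:=\mean_\mu[V\cdot aV]$.

\begin{lemma}\label{lem:env}
\begin{itemize}
\item[(i)] $\bP$ is invariant under $\sigma_t:(\omega,X)\mapsto(\eta_t,X_{t+\cdot}-X_t)$. Its restriction to the time interval $[0,t]$ is invariant under the reversal $(\omega,X)\mapsto(\eta_t,X_{t-\cdot}-X_t)$. The map $\sigma_1$ is ergodic.
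\item[(ii)] If $F^\omega\in C^\infty(\R^d)$ and $\nabla F^\omega(x)=V(\tau_x\omega)$, then
\[
\bE\Bigl[\sup_{s\leq t}|F^\omega(X_s)-F^\omega(X_0)|^2\Bigr]\leq20\,t\,\|V\|_a^2/\bar\theta.
\]
In particular $\sup_{s\leq1}|X_s|\in L^2(\bP)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $Q:=[0,1)^d$, and let $F\geq0$ be invariant under all maps $(\omega,X)\mapsto(\tau_z\omega,X-z)$. Decompose according to the cube $z+Q$, $z\in\Z^d$, that contains $X_t$, and translate by $z$. This gives
\[
\bar\theta\,\bE[F]=\mean_\mu\mean_m^\omega[F;X_0\in Q]=\mean_\mu\mean^\omega_m[F;X_t\in Q].
\]
Both invariance properties now follow from the stationarity and reversibility of $\PR_m^\omega$. By the Markov property and martingale convergence, a $\sigma_1$-invariant event agrees almost surely with some $\{\eta_0\in A\}$, where $1_A(\eta_1)=1_A(\eta_0)$ almost surely. By Lemma \ref{lem:irr}, $x\mapsto1_A(\tau_x\omega)$ is almost everywhere constant. Hence $\mu(A)\in\{0,1\}$.

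(ii) Call the supremum $Z^2$. Integrating \eqref{eq:LZ} over $\omega$, and using \eqref{eq:palm} and (i), we get
\[
\bar\theta\,\bE\bigl[Z^2\,|B_R\cap(B_R-X_t)|\bigr]\leq20\,t\,|B_R|\,\|V\|_a^2.
\]
Divide by $|B_R|$ and apply Fatou's lemma as $R\to\infty$.
\end{proof}

\subsection{The martingale part}

Let $\mathcal C$ be the linear span of the random variables $\phi=\int\psi(\tau_x\omega)\zeta(x)\,dx$, with $\psi$ bounded and $\zeta\in C_0^\infty(\R^d)$. The fields $\phi^\omega$ are smooth with bounded derivatives, and $D\phi(\omega):=\nabla\phi^\omega(0)$ has mean zero. For $i=1,\dots,d$ choose a sequence $\phi^i_k\in\mathcal C$ that is minimizing for $\|e_i+D\phi\|_a$, with $\|D\phi^i_{k+1}-D\phi^i_k\|_a\leq2^{-k}$. The limit $V^i$ of $e_i+D\phi_k^i$ satisfies $\mean_\mu[aV^i\cdot D\phi]=0$ for all $\phi\in\mathcal C$. This says that $(aV^i)^\omega$ is almost surely divergence free. Since
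\begin{equation}\label{eq:CS}
\mean_\mu|V|\leq\mean_\mu[\lambda^{-1}]^{1/2}\|V\|_a,
\end{equation}
we also have $\mean_\mu[V^i]=e_i$.

Write $\phi_k=(\phi_k^1,\dots,\phi_k^d)$ and $y_k(x):=x+\phi_k(\tau_x\omega)$. By Lemma \ref{lem:env}(ii), the limit
\begin{equation}\label{eq:Y}
Y_t:=\lim_{k\to\infty}\bigl(y_k(X_t)-y_k(X_0)\bigr)
\end{equation}
exists uniformly on compact time intervals, almost surely and in $L^2(\bP)$. It satisfies $Y_{n+1}-Y_n=Y_1\circ\sigma_n$. We define $\Sigma:=\bE[Y_1Y_1^T]$.

\begin{proposition}\label{prop:mart}
The matrix $\Sigma$ is positive definite. For almost every $\omega$, $(Y_n)_{n\in\mathbb N}$ is a martingale under $\bP^\omega$, and $\eps Y_{\lfloor t/\eps^2\rfloor}$ converges in law to a Brownian motion with covariance $\Sigma$.
\end{proposition}
\begin{proof}
Let $v\geq0$ be bounded and supported in a ball $B$, and let $T_B$ be the exit time from $B$. The errors in \eqref{eq:Y} are summable. So by \eqref{eq:palm}, for almost every $\omega$, the convergence holds uniformly on $[0,1]$ in $L^1(\PR^\omega_{vm})$. Likewise $\nabla y_k^i\to(V^i)^\omega$ locally in the energy norm. Lemma \ref{lem:dynkin} gives, with $w:=\int_0^1P^B_sv\,ds\in\F_B$,
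\[
\mean^\omega_{vm}[Y^i_{1\wedge T_B}]=-\lim_k\E(y^i_k,w)=-\int(aV^i)^\omega\cdot\nabla w\,dx=0.
\]
Letting $B\uparrow\R^d$ and varying $v$, we get $\bE^\omega[Y_1]=0$ almost surely. Hence $(Y_n)$ is a martingale.

Apply the ergodic theorem along $(\eta_n)$ to the functions $\bE^\omega[Y_1Y_1^T]$ and $\bE^\omega[|Y_1|^2;|Y_1|>K]$, $K\in\mathbb N$. It shows that, $\bP^\omega$-almost surely for almost every $\omega$, the averaged conditional covariances tend to $\Sigma$ and the conditional Lindeberg condition holds. The martingale functional central limit theorem \cite{Helland} gives the convergence.

By Poincar\'e's inequality, $y_k-(y_k)_{B_1}$ converges in $W^{1,1}_{loc}$ and almost everywhere to some $y$ with $\nabla y^i=(V^i)^\omega$. Thus $Y_1=y(X_1)-y(X_0)$, $\PR_m^\omega$-almost everywhere. If $\xi\cdot\Sigma\xi=0$, then $\xi\cdot y$ is constant by Lemma \ref{lem:irr}, and so $\xi=\sum_i\xi_i\mean_\mu[V^i]=0$.
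\end{proof}

\subsection{Good sets and excursions}

\begin{lemma}\label{lem:good}
For every $\delta>0$ there are sets $A_k\subset\Omega$ with $\mu(\bigcup_kA_k)=1$, and constants $c_k$, such that $\bP$-almost surely
\[
|Y_n-X_n|\leq c_k+\delta|X_n|\quad\text{whenever }\eta_0\in A_k\text{ and }\eta_n\in A_k.
\]
\end{lemma}
\begin{proof}
Let $H_k:=\sum_{j\geq k}|D\phi_{j+1}-D\phi_j|$. By \eqref{eq:CS}, $\mean_\mu[H_k]\to0$. With $C_d$ as in \eqref{eq:haj}, put
\[
A_k:=\{\omega:\ 2C_d\,\M H_k^\omega(0)\leq\delta\}.
\]
Then $\mu(A_k)\to1$ by \eqref{eq:wiener}. If $\omega$ and $\tau_x\omega$ belong to $A_k$, then \eqref{eq:haj} for the smooth function $(\phi_l-\phi_k)^\omega$ gives, for all $l>k$,
\[
|\phi_l(\tau_x\omega)-\phi_l(\omega)|\leq2\sup|\phi_k|+\delta|x|.
\]
Take $x=X_n$ and let $l\to\infty$ in \eqref{eq:Y}.
\end{proof}

\begin{lemma}\label{lem:exc}
Let $\mu(A)>0$, $T:=\min\{n\in\mathbb N,\ n\geq1:\eta_n\in A\}$ and $W:=\sup_{t\leq T}|X_t|+\max_{n\leq T}|Y_n|$. Then
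\[
\bE[W^2;\eta_0\in A]<\infty.
\]
\end{lemma}
\begin{proof}
The time $T$ is almost surely finite. Kac's formula for the ergodic map $\sigma_1$ states that
\begin{equation}\label{eq:kac}
\bE\Bigl[\sum_{j=0}^{T-1}F\circ\sigma_j;\ \eta_0\in A\Bigr]=\bE[F]\qquad\text{for }F\geq0.
\end{equation}
Let $M_n=\sum_{j<n}M_1\circ\sigma_j$ be a square integrable martingale for the filtration generated by $\omega$ and $X$. Doob's inequality, the orthogonality of the stopped increments and \eqref{eq:kac} give
\begin{equation}\label{eq:doob}
\bE\Bigl[\max_{n\leq T}|M_n|^2;\ \eta_0\in A\Bigr]\leq4\,\bE[|M_1|^2].
\end{equation}
This applies to $Y$. It also applies to $M_n:=X_n-\sum_{j<n}b(\eta_j)$, where $b(\omega):=\bE^\omega[X_1]$ belongs to $L^2(\nu)$.

On the event $\{\eta_0\in A,\ T=N\}$, let
\[
\hat M_n:=X_{N-n}-X_N-\sum_{j<n}b(\eta_{N-j}),\qquad0\leq n\leq N,
\]
be the same functional of the path reversed at time $N$. This event is invariant under that reversal. Using Lemma \ref{lem:env}(i) and summing over $N$, we see that \eqref{eq:doob} holds for $\hat M$ too. Directly from the definitions,
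\[
2X_n=M_n+\hat M_{T-n}-\hat M_T+b(\eta_0)-b(\eta_n),\qquad0\leq n\leq T.
\]
It remains to control the terms with $b$ and the motion between integer times. Their squares are at most $\sum_{j<T}F\circ\sigma_j$, where $F:=|b(\eta_0)|^2+|b(\eta_1)|^2+\sup_{s\leq1}|X_s|^2$ is integrable. We conclude by \eqref{eq:kac}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}(i)]
Fix $\delta\in(0,1/2]$, and let $A=A_k$ be one of the sets of Lemma \ref{lem:good}, with $\mu(A)>0$. On $\{\eta_0\in A\}$ let $0=T_0<T_1<\dots$ be the integer times at which $\eta$ lies in $A$, and put $W_i:=W\circ\sigma_{T_i}$. The induced map $\sigma_T$ preserves $\bP(\,\cdot\,|\,\eta_0\in A)$, so the $W_i$ are identically distributed under this measure. By Lemma \ref{lem:exc} and the Borel--Cantelli lemma, $n^{-1/2}\max_{i\leq n}W_i\to0$ almost surely. This then holds $\bP^\omega$-almost surely for almost every $\omega\in A$.

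Lemma \ref{lem:good} gives $|X_{T_i}-Y_{T_i}|\leq2c_k+2\delta|Y_{T_i}|$. Every $t\leq n$ lies in some interval $[T_i,T_{i+1})$ with $i\leq T_i\leq n$. Therefore
\[
\sup_{t\leq n}|X_t-Y_{\lfloor t\rfloor}|\leq2c_k+2\delta\max_{j\leq n}|Y_j|+\max_{i\leq n}W_i.
\]
Almost every $\omega$ belongs, for each rational $\delta$, to one of the sets $A_k$. Moreover $n^{-1/2}\max_{j\leq n}|Y_j|$ is tight under $\bP^\omega$ by Proposition \ref{prop:mart}. Hence $n^{-1/2}\sup_{t\leq n}|X_t-Y_{\lfloor t\rfloor}|\to0$ in $\bP^\omega$-probability, and Proposition \ref{prop:mart} gives the result.
\end{proof}

\subsection{Application to the Random Conductance Model}

\begin{theorem}\label{thm:lattice}
Let $c(e)\in(0,\infty)$ be stationary and ergodic conductances on the nearest neighbor edges of $\Z^d$, with $\mean_\mu[c(e)+c(e)^{-1}]<\infty$ for every $e$. For almost every environment, the discrete time, constant speed and variable speed walks started at $0$ satisfy the invariance principle with deterministic positive definite covariances.
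\end{theorem}
\begin{proof}
Let $X$ be the discrete time walk, $\theta:=\sum_{|z|=1}c(0,z)$, and let $\bP$ be the annealed law with $\omega$ distributed according to $\nu$. The counterparts of Lemma \ref{lem:env}(i), of \eqref{eq:Y} and of Proposition \ref{prop:mart} are classical under these assumptions, see \cite[Sections 2 and 3]{Biskup}. Here the $\phi_k$ are bounded, $D_z\phi=\phi\circ\tau_z-\phi$, and $\|D\phi\|_a^2=\sum_{|z|=1}\mean_\mu[c(0,z)|D_z\phi|^2]$. The inequalities \eqref{eq:CS}, \eqref{eq:haj} and \eqref{eq:wiener} hold on $\Z^d$ with the same proofs, and the steps of $X$ are bounded. Nothing else was used in the previous subsection, which thus gives the result for $X$. The continuous time walks are time changes of $X$ whose clocks grow asymptotically linearly, at a deterministic positive rate, by the ergodic theorem.
\end{proof}

\section{Local Central Limit Theorems}\label{sec:lclt}

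We fix a typical $\omega$ and drop it from the notation. An index $\rho$ refers to the dilation about $o$. Once the density is known to exist we write
\[
u_\rho(t,x):=\rho^dp_{\rho^2t}(o,o+\rho x).
\]

\subsection{Convergence in total variation}

\begin{proof}[Proof of Theorem \ref{thm:first}(ii)]
We have $\Gamma_K=\{x:\tau_x\omega\in\Omega_K\}$ for increasing sets $\Omega_K$, and $\nu(\Omega_K^c)\to0$ by \eqref{eq:wiener}. For almost all $o$, $h_{K,t}(o)=\bE^{\tau_o\omega}[t^{-1}\int_0^t1_{\Omega_K^c}(\eta_s)\,ds]$. By Lemma \ref{lem:env}(i) and the ergodic theorem, for almost all $o$,
\begin{equation}\label{eq:h}
\lim_{K\to\infty}h_{K,t}(o)=0\quad(t>0),\qquad\lim_{t\to\infty}h_{K,t}(o)=\nu(\Omega_K^c)\quad(K\in\mathbb N).
\end{equation}
By the differentiation theorem for the measure $m$, we may also assume that $\int Ff_\eps\,dm\to F(o)$ as $\eps\to0$, for $F=h_{K,t}$ and $F=P_t\zeta$. Here $K\in\mathbb N$, $t$ is rational, and $\zeta$ runs over a countable dense set of continuous functions with compact support. In particular, for rational $t$ the measures $(P_tf_\eps)\,m$ converge weakly to the law $\pi_t$ of $X_t$ under $\PR_o$.

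Proposition \ref{prop:nonconc} now gives, first for open and then for Borel sets $E$,
\begin{equation}\label{eq:pi}
\pi_t(E)\leq\ell\,m(E)+C(d,K)\,t^{-1}\ell^{-2/d}+h_{K,t}(o).
\end{equation}
If $m(E)=0$, we let $\ell\to\infty$ and then $K\to\infty$ and get $\pi_t(E)=0$. So the density exists for rational $t$. By the Markov property and symmetry it exists for all $t>0$, and $p_{t+s}(o,\cdot)=P_sp_t(o,\cdot)$.

Fix $\delta>0$, and choose $s=s(\rho)\in[1/4,1/2]$ with $t:=s\rho^2$ rational. Apply \eqref{eq:pi} at the level $\ell\rho^{-d}$ to the set where $p_t(o,\cdot)$ exceeds that level. By \eqref{eq:h}, choosing first $K$ and then $\ell$ large, we get $\int(u_\rho(s)-\ell)_+\,dm_\rho\leq\delta$ for all large $\rho$. Hence $v_\rho:=P^\rho_{1-s}(u_\rho(s)\wedge\ell)$ satisfies
\[
0\leq v_\rho\leq u_\rho(1)\wedge\ell,\qquad\int(u_\rho(1)-v_\rho)\,dm_\rho\leq\delta,\qquad\E^\rho(v_\rho,v_\rho)\leq\|u_\rho(s)\wedge\ell\|^2_{L^2(m_\rho)}\leq\ell.
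\]
By the spatial ergodic theorem, $\theta_\rho\to\bar\theta$ weakly in $L^1_{loc}$, and $\lambda_\rho^{-1}$ stays bounded in $L^1_{loc}$. By \eqref{eq:W11}, $v_\rho$ is bounded in $W^{1,1}_{loc}$. So every sequence $\rho\to\infty$ has a subsequence along which $v_\rho\to v$ almost everywhere. The $\theta_\rho$ are uniformly integrable along it, hence $\int_B|v_\rho-v|\,dm_\rho\to0$ for every ball $B$.

By part (i), $u_\rho(1)\,m_\rho\to\bar\theta g_1\,dx$ weakly. It follows that $v\leq g_1$, and along the subsequence
\[
\limsup\int_B(g_1-u_\rho(1))_+\,dm_\rho\leq\bar\theta\int_B(g_1-v)\,dx=\lim\int_B(u_\rho(1)-v_\rho)\,dm_\rho\leq\delta.
\]
Thus $\int_B(g_1-u_\rho(1))_+\,dm_\rho\to0$ as $\rho\to\infty$. Since $m_\rho(B_R)\leq CR^d$ for $\rho,R\geq1$, the tails of $g_1m_\rho$ are uniformly small. So we may replace $B$ by $\R^d$, and also $\int g_1\,dm_\rho\to1=\int u_\rho(1)\,dm_\rho$. Together these give $\int|u_\rho(1)-g_1|\,dm_\rho\to0$, which is \eqref{eq:L1}.
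\end{proof}

\subsection{Uniform convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Choose increasing functions $\Phi,\Psi\geq0$, with $\Phi(z)/z\to\infty$ and $\Psi(z)\to\infty$ as $z\to\infty$, such that
\[
H:=\Lambda^p+\theta^r+\Phi(\Lambda)+\Phi(\lambda^{-q})+\Psi(1/\theta)
\]
is $\mu$-integrable. Terms with an infinite exponent are omitted. By \eqref{eq:wiener}, $\M H^\omega(o)<\infty$ for almost all $o$, and for such $o$ the family of all dilations about $o$ satisfies $(b.2)$. Letting $\eps\to0$ in Proposition \ref{prop:upper} gives
\begin{equation}\label{eq:ub}
u_\rho(t,x)\leq C(\sqrt t\vee|x|)^{-d},
\end{equation}
first when $\rho^2t$ is rational, and then in general because $\pi_t$ is weakly continuous in $t$.

In particular $u_\rho(1/2)$ is bounded in $L^\infty$ and in $L^2(m_\rho)$. By \eqref{eq:L1}, $u_\rho(t)\to g_t$ in measure for every $t>0$. Proposition \ref{prop:par}, started at time $1/2$, shows that $u_\rho(1)\to g_1$ in $L^\infty(B_R)$ for every $R$. Outside $B_R$ both functions are at most $CR^{-d}$ by \eqref{eq:ub}. This proves \eqref{eq:Linfty}.

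Suppose now that the four fields are locally bounded. By the local De Giorgi--Nash--Moser theory, $p_t(x,y)$ has a continuous version, for which the Chapman--Kolmogorov equation and $\int p_t(o,\cdot)\,dm=1$ hold everywhere. Fix any $o$. For almost every $z$, \eqref{eq:L1} gives $\|p_{t-1}(z,\cdot)-g_t(\cdot-o)\|_{L^1(m)}\to0$, and these norms are bounded uniformly in $z$ and $t\geq2$. Integrating against $p_1(o,z)\,m(dz)$ gives \eqref{eq:L1} at $o$. Moreover $\M H^\omega(o)<\infty$, because $H^\omega$ is locally bounded, and $P_tf_\eps\to p_t(o,\cdot)$ pointwise. So the argument above applies at $o$.
\end{proof}

\section{Optimality of the Moment Conditions}\label{sec:opt}

\subsection{Traps and wires}

A \emph{defect} is a compact set $D\subset B_2$ together with coefficients $a,\lambda,\Lambda,\theta$ on $D$ that satisfy the ellipticity bounds and are bounded above and away from zero. We say that it has \emph{cost at most $\eps$} if
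\[
\int_D(1+\Lambda^p+\lambda^{-q}+\theta^r)\,dx\leq\eps.
\]
If an exponent is infinite, we omit its term and require instead that the corresponding function $\Lambda$, $\lambda^{-1}$ or $\theta$ is at most $1$.

\begin{proposition}\label{prop:defect}
Let $(p,q,r)$ be not admissible and let $\eps\in(0,1)$. There is a defect of cost at most $\eps$ for which no continuous $U\in H^1(B_2)$ has the three properties
\begin{equation}\label{eq:three}
|U|\leq1,\qquad\eps\leq-LU\leq1\ \text{ in the interior of }D,\qquad\inf_{B(0,\eps)}U\geq\eps+\sup_{B(e_1/2,\eps)}U.
\end{equation}
One can take $\theta=\Lambda$ if $r=p$, and $\theta\equiv1$ if $r=\infty$.
\end{proposition}
\begin{proof}
\emph{Case 1: the condition on $(q,r)$ fails.} This is always the case if $r=p$. Let $D=\bar B_R$ and
\[
w(s):=\min\{H,\ s^{-d}|\log s|^{-3/2}\},\qquad H\geq1.
\]
Choose $R$ so small that, for all $H$, the function $w$ is non-increasing and at least $1$ on $(0,R]$, and $4\int_Dw(|x|)\,dx\leq\eps$. Put $\theta:=w(|x|)^{1/r}$ and $\lambda:=w(|x|)^{-1/q}$. Let $\Lambda:=\theta$ if $r=p$, and $\Lambda:=\lambda$ otherwise. Let $a$ have the eigenvalue $\lambda$ in the radial direction and $\Lambda$ in the tangential directions. The cost is at most $\eps$.

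The solution of $-Lw_D=1$ with zero boundary values is radial, and
\[
w_D(0)=\int_0^R\frac{w(s)^{1/q}}{s^{d-1}}\int_0^sw(t)^{1/r}t^{d-1}\,dt\,ds\geq\frac1d\int_0^Rs\,w(s)^{\frac1q+\frac1r}\,ds.
\]
This tends to infinity with $H$. For $1/q+1/r>2/d$ that is clear. For $1/q+1/r=2/d$ and $d\geq3$, the last integrand increases to $s^{-1}|\log s|^{-3/d}$, which is not integrable. In the remaining case $d=2$, $r=1$, $q=\infty$, the exact expression increases to $\int_0^R2s^{-1}|\log s|^{-1/2}ds=\infty$. By the maximum principle, \eqref{eq:three} implies $U\geq-1+\eps w_D$ on $D$. For large $H$ this contradicts $U\leq1$.

\medskip
\emph{Case 2: $d\geq3$, $1/p+1/q\geq2/(d-1)$ and $(d,p,q)\neq(3,1,\infty)$.} If $p=1$ the inequality is strict, so after increasing $p$ slightly we may assume $p>1$. We use a conducting core inside an insulating coat, as in the elliptic examples of \cite{AAKT}; see also \cite{FSS,BCKW}. At the critical exponents a straight wire of small cost leaks too much. We therefore taper it exponentially, which creates a strong drift along the core.

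We choose $\gamma$ small, then $N$ large, then $\rho_0<\min\{\gamma,\eps\}$ small. Put $\beta:=(d-1)(1-1/p)$, $\rho(s):=\rho_0e^{-Ns/\beta}$ and
\[
D:=\{(s,\rho(s)y):\ 0\leq s\leq1,\ y\in\R^{d-1},\ |y|\leq2\},\qquad
\alpha:=\begin{cases}\gamma\,\rho^{-(d-1)/p},&|y|\leq1,\\ \gamma^{-1}\rho^{2-(d-1)/p},&1<|y|\leq2.\end{cases}
\]
Write $\tilde U(s,y):=U(s,\rho(s)y)$. Let $\theta:=1$, and define $a$ by
\[
a\nabla U\cdot\nabla U=\alpha\bigl(|\partial_s\tilde U|^2+\rho^{-2}|\nabla_y\tilde U|^2\bigr).
\]
For small $\rho_0$ the slope $\rho'$ is small, and we can take $\lambda=\alpha/2$ and $\Lambda=2\alpha$. On all of $D$ we have $\gamma^{-1}\rho^{(d-1)/q}\leq\alpha\leq\gamma\rho^{-(d-1)/p}$. Since $dx=\rho^{d-1}ds\,dy$, the cost is at most $C\gamma\leq\eps$.

Let $J:=1$ on $(0,1/2)$ and $J:=-e^{-N/2}$ on $(1/2,1)$, and put $f(s):=\int_0^se^{Nt}J(t)\,dt$. Then $f(0)=f(1)=0$ and $0\leq e^{-Ns}f\leq1/N$. Fix $\phi\in C_0^\infty(\{|y|<2\})$ with $0\leq\phi\leq1$ and $\phi=1$ near $\{|y|\leq1\}$. Let $c_0:=\gamma\rho_0^\beta$, so that $\alpha\rho^{d-1}=c_0e^{-Ns}$ in the core. For the test function $\psi$ given by $\tilde\psi=c_0^{-1}f(s)\phi(y)$, an integration by parts in $y$ gives
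\[
\E(U,\psi)=\iint_{|y|<1}J\,\partial_s\tilde U\,ds\,dy+\gamma^{-2}\iint_{1<|y|<2}\bigl(\rho^2J\phi\,\partial_s\tilde U-e^{-Ns}f\,\tilde U\Delta\phi\bigr)\,ds\,dy.
\]
Assume \eqref{eq:three}. The first integral is at least $c_d(\eps-2e^{-N/2})$, where $c_d$ is the volume of the unit ball of $\R^{d-1}$. The function $\rho^2J$ is bounded by $\rho_0^2$ and is monotone on each half of $(0,1)$. Integrating by parts in $s$, we see that the second term has modulus at most $C\gamma^{-2}(\rho_0^2+1/N)$. On the other hand, $\rho^{d-1}\leq\rho^\beta=\gamma^{-1}c_0e^{-Ns}$ gives
\[
\E(U,\psi)\leq\int\psi\,dx\leq C/(\gamma N).
\]
For large $N$ and small $\rho_0$ these bounds are incompatible.

\medskip
\emph{Case 3: $(d,p,q)=(3,1,\infty)$.} Choose $\gamma$, $N$ and a constant $\rho$ in this order. Let $D:=[0,1]\times\{z\in\R^2:|z|\leq\sqrt\rho\}$ and $\theta:=1$. Let $a$ be scalar, equal to $\gamma e^{-Ns}\rho^{-2}$ for $|z|\leq\rho$ and to $1$ elsewhere. For small $\rho$ we have $a\geq1$, and the cost is at most $C\gamma$.

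Test with $\psi:=\gamma^{-1}f(s)\phi(z)$, where $\phi(z):=\Phi(\log|z|/\log\rho)$ and $\Phi$ is smooth and non-decreasing, equal to $0$ on $(-\infty,2/3]$ and to $1$ on $[3/4,\infty)$. Then $\int|\Delta\phi|\,dz\leq C/|\log\rho|$. Under \eqref{eq:three}, the core contributes at least $\pi(\eps-2e^{-N/2})$ to $\E(U,\psi)$. By the same integrations by parts, the rest of $\E(U,\psi)$ has modulus at most $C(\gamma,N)(\rho+1/|\log\rho|)$, and so does $\int\psi\,dx$. For small $\rho$ this is again a contradiction.
\end{proof}

\subsection{Construction of the environment}

We superpose randomly shifted periodic arrays of defects on widely separated scales. A construction of this type is used in \cite{BBT}.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $D_k$ be the defect of Proposition \ref{prop:defect} for $\eps=2^{-k}$, regarded as a subset of the torus $\mathbb T:=\R^d/5\Z^d$. Choose $1=n_0<n_1<\dots$, tending to infinity, such that the numbers $1/n_k$ are linearly independent over $\mathbb Q$ and the $(kn_{k-1}/n_k)$-neighborhood of $D_k$ has volume at most $2^{1-k}$. This is possible because $D_k$ is compact.

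Let $\Omega:=\prod_{k\geq1}\mathbb T$ with its Haar probability measure, and $\tau_x\omega:=(\omega_k+x/n_k)_k$. No non-trivial character is invariant, so the action is ergodic. Almost surely $\omega_k\in D_k$ for only finitely many $k$. We define the coefficients at $\omega$ to be those of $D_k$ at the point $\omega_k$, for the largest such $k$. If there is no largest one, we put $a=I$ and $\lambda=\Lambda=\theta=1$. The costs are summable, so $(a.1)$ and $(a.2)$ hold.

By the Borel--Cantelli lemma, almost surely the defects of level $k$ miss $B(0,kn_{k-1})$ for all large $k$. Fix such an $\omega$. Then the four fields are locally bounded. Moreover, for large $k$, every defect of level $k$ contained in $B(0,kn_k)$ is untouched by the higher levels.

Suppose that the $\limsup$ in the theorem vanishes for some $o$ and $R$. Choose a closed ball $B^*$ of radius $5\sqrt d+2$ on which $e_1\cdot\Sigma^{-1}x>0$. Then choose $T$ so large that $B^*\subset B(0,R\sqrt T)$ and $g_T>g_{2T}$ on $B^*$. By our supposition $u_{n_k}(t,x)\to g_t(x)$ uniformly on $[T,2T]\times B^*$. Let $U_k:=\int_T^{2T}u_{n_k}(t)\,dt$, and let $L_k$ be the generator of the medium dilated by $n_k$ about $o$. Then, uniformly on $B^*$,
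\[
U_k\to\bar U:=\int_T^{2T}g_t\,dt,\qquad-L_kU_k=u_{n_k}(T)-u_{n_k}(2T)\to g_T-g_{2T}>0,
\]
and $\partial_1\bar U<0$ on $B^*$. For large $k$ the dilated medium contains an untouched copy $x_k+D_k$ of the defect with $x_k+B_2\subset B^*$. For a small fixed $c>0$ and all large $k$, the function $cU_k(x_k+\cdot)$ therefore satisfies \eqref{eq:three} with $\eps=2^{-k}$. This contradicts Proposition \ref{prop:defect}.
\end{proof}

\appendix

\section{Facts on Dirichlet Forms}

Assume $(b.1)$. For every ball $B$,
\begin{equation}\label{eq:W11}
\int_B|\nabla u|\,dx\leq\Bigl(\int_B\lambda^{-1}dx\Bigr)^{1/2}\E(u,u)^{1/2}.
\end{equation}
An $\E_1$-Cauchy sequence in $C_0^\infty(\R^d)$ converges in measure. By \eqref{eq:W11} and Poincar\'e's inequality it then converges in $W^{1,1}_{loc}$. Hence the form is closable and $\F\subset W^{1,1}_{loc}$. The closure is a regular strongly local Dirichlet form, and so it defines an $m$-symmetric diffusion \cite{FOT}. In the following lemmas we assume that this diffusion does not explode.

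\begin{lemma}\label{lem:irr}
If $F$ is measurable and $F(X_1)=F(X_0)$, $\PR_m$-almost everywhere, then $F$ is almost everywhere constant.
\end{lemma}
\begin{proof}
Let $A=\{F>c\}$. Multiplication by $1_A$ commutes with $P_1$, hence with every $P_t$ by the spectral theorem, and so it preserves $\F$. Thus $1_A\in W^{1,1}_{loc}$, which forces $1_A$ to be constant.
\end{proof}

Let $F$ be smooth, or a quasi-continuous element of $\F$. The Lyons--Zheng decomposition \cite{LZ}, \cite[Theorem 5.7.1]{FOT} states that, $\PR_m$-almost everywhere,
\[
F(X_s)-F(X_0)=\tfrac12M_s+\tfrac12(M_{t-s}-M_t)\circ\mathsf r_t,\qquad0\leq s\leq t.
\]
Here $\mathsf r_t$ is time reversal on $[0,t]$, and $M$ is a continuous local martingale with bracket $2\int_0^\cdot(\theta^{-1}a\nabla F\cdot\nabla F)(X_s)\,ds$. Reversibility and Doob's inequality give, for every Borel set $B\subset\R^d$,
\begin{equation}\label{eq:LZ}
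\mean_m\Bigl[\sup_{s\leq t}|F(X_s)-F(X_0)|^2;\ X_0,X_t\in B\Bigr]\leq20\,\mean_m\Bigl[\int_0^t\frac{a\nabla F\cdot\nabla F}\theta(X_s)\,ds;\ X_0\in B\Bigr].
\end{equation}

\begin{lemma}\label{lem:dynkin}
Let $B$ be a ball with exit time $T_B$, let $v\geq0$ be bounded and supported in $B$, and let $F$ be smooth. Then
\[
\mean_{vm}\bigl[F(X_{1\wedge T_B})-F(X_0)\bigr]=-\E\Bigl(F,\int_0^1P_s^Bv\,ds\Bigr).
\]
\end{lemma}
\begin{proof}
For $F=G_1f$, with $f$ continuous of compact support, this is Dynkin's formula combined with the symmetry of $P^B_s$. Such functions are dense in $\F$. Both sides are $\E_1$-continuous in $F$, the left side by \eqref{eq:LZ} applied to the set $\R^d$. So the identity holds on $\F$. A smooth $F$ agrees near $\bar B$ with an element of $C_0^\infty(\R^d)$.
\end{proof}

\section{Maximal Inequalities}

Let $f\in W^{1,1}_{loc}(\R^d)$, scalar or with values in $\R^d$. Summing the $L^1$ Poincar\'e inequality over dyadic balls gives, at Lebesgue points $x$ and $y$ (see \cite{Hajlasz}),
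\begin{align}
|f(x)-(f)_{B(x,\rho)}|&\leq C_d\,\rho\,\M|\nabla f|(x),\label{eq:tele}\\
|f(x)-f(y)|&\leq C_d\,|x-y|\,\bigl(\M|\nabla f|(x)+\M|\nabla f|(y)\bigr).\label{eq:haj}
\end{align}
For $H\in L^1(\mu)$, Wiener's maximal ergodic inequality \cite{Wiener} states that
\begin{equation}\label{eq:wiener}
\mu\bigl(\M H^\omega(0)>s\bigr)\leq C_d\,s^{-1}\,\mean_\mu|H|,\qquad s>0.
\end{equation}
We use the spatial ergodic theorem in the form that, almost surely, $H^\omega(\rho\,\cdot)\to\mean_\mu[H]$ weakly in $L^1_{loc}(\R^d)$ as $\rho\to\infty$ \cite[Section 7.1]{JKO}.

\begin{thebibliography}{99}\small

\bibitem{Andres} S. Andres. Homogenization theory of random walks in degenerate random environment. arXiv:2504.06690.

\bibitem{ADS15} S. Andres, J.-D. Deuschel, M. Slowik. Invariance principle for the random conductance model in a degenerate ergodic environment. \emph{Ann. Probab.} 43 (2015).

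\bibitem{ADS16} S. Andres, J.-D. Deuschel, M. Slowik. Harnack inequalities on weighted graphs and some applications to the random conductance model. \emph{Probab. Theory Related Fields} 164 (2016).

\bibitem{AT} S. Andres, P. A. Taylor. Local limit theorems for the random conductance model and applications to the Ginzburg--Landau $\nabla\phi$ interface model. \emph{J. Stat. Phys.} 182 (2021).

\bibitem{AAKT} S. Armstrong, B. Avelin, T. Kuusi, A. Turpeinen. Coarse ellipticity and De Giorgi--Nash--Moser theory in the optimal range. arXiv:2610.11879.

\bibitem{BM} M. Ba, P. Mathieu. A Sobolev inequality and the individual invariance principle for diffusions in a periodic potential. \emph{SIAM J. Math. Anal.} 47 (2015).

\bibitem{BBT} M. Barlow, K. Burdzy, \'A. Tim\'ar. Comparison of quenched and annealed invariance principles for random conductance model. \emph{Probab. Theory Related Fields} 164 (2016).

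\bibitem{BSqip} P. Bella, M. Sch\"affner. Quenched invariance principle for random walks among random degenerate conductances. \emph{Ann. Probab.} 48 (2020).

\bibitem{BSell} P. Bella, M. Sch\"affner. Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations. \emph{Comm. Pure Appl. Math.} 74 (2021). Statements are numbered as in arXiv:1901.07958.

\bibitem{BSpar} P. Bella, M. Sch\"affner. Non-uniformly parabolic equations and applications to the random conductance model. \emph{Probab. Theory Related Fields} 182 (2022).

\bibitem{Biskup} M. Biskup. Recent progress on the random conductance model. \emph{Probab. Surv.} 8 (2011).

\bibitem{BCKW} M. Biskup, X. Chen, T. Kumagai, J. Wang. Quenched invariance principle for a class of random conductance models with long-range jumps. \emph{Probab. Theory Related Fields} 180 (2021).

\bibitem{BP} M. Biskup, T. M. Prescott. Functional CLT for random walk among bounded random conductances. \emph{Electron. J. Probab.} 12 (2007).

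\bibitem{BG} L. Boccardo, T. Gallou\"et. Non-linear elliptic and parabolic equations involving measure data. \emph{J. Funct. Anal.} 87 (1989).

\bibitem{CD15} A. Chiarini, J.-D. Deuschel. Local central limit theorem for diffusions in a degenerate and unbounded random medium. arXiv:1501.03476.

\bibitem{CD16} A. Chiarini, J.-D. Deuschel. Invariance principle for symmetric diffusions in a degenerate and unbounded stationary and ergodic random medium. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016).

\bibitem{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein, W. D. Wick. An invariance principle for reversible Markov processes. Applications to random motions in random environments. \emph{J. Stat. Phys.} 55 (1989).

\bibitem{FSS} B. Franchi, R. Serapioni, F. Serra Cassano. Irregular solutions of linear degenerate elliptic equations. \emph{Potential Anal.} 9 (1998).

\bibitem{FOT} M. Fukushima, Y. Oshima, M. Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. De Gruyter, 1994.

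\bibitem{Hajlasz} P. Haj\l asz. Sobolev spaces on an arbitrary metric space. \emph{Potential Anal.} 5 (1996).

\bibitem{Helland} I. S. Helland. Central limit theorems for martingales with discrete or continuous time. \emph{Scand. J. Statist.} 9 (1982).

\bibitem{JKO} V. V. Jikov, S. M. Kozlov, O. A. Oleinik. \emph{Homogenization of Differential Operators and Integral Functionals}. Springer, 1994.

\bibitem{LZ} T. J. Lyons, W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158 (1988).

\bibitem{Mathieu} P. Mathieu. Quenched invariance principles for random walks with random conductances. \emph{J. Stat. Phys.} 130 (2008).

\bibitem{Talenti} G. Talenti. Elliptic equations and rearrangements. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 3 (1976).

\bibitem{Wiener} N. Wiener. The ergodic theorem. \emph{Duke Math. J.} 5 (1939).

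\end{thebibliography}

\end{document}
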